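# Strichartz estimates in arbitrary electromagnetic fields of critical decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global Strichartz estimates, including the endpoint, for the Schrödinger equation in every magnetic field with $|B(x)|\le M|x|^{-2}$. The constant $M$ is arbitrary, and no homogeneity, continuity or non-trapping condition is imposed. The result holds in all dimensions $n\ge2$ (the endpoint requires $n\ge 3$), and it fails if $M$ is replaced by any function tending to infinity. We also allow large electric potentials of size $|x|^{-2}$ and large measurable short-range first order terms, provided zero energy is regular. The same proof covers the wave, Klein–Gordon and Dirac equations.

## 1. Introduction

Write $r=|x|$, $D=-i\nabla$, $D_A=D+A$ and $B=dA$. For the operator $D_A^2+V$, the scaling-critical sizes are $|A|\sim r^{-1}$ and $|B|,|V|\sim r^{-2}$.

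### 1.1. Previous results

D'Ancona and Fanelli [DF] proved non-endpoint Strichartz estimates for the Schrödinger, wave, Klein–Gordon and Dirac equations with small magnetic potentials of subcritical size. Later work goes in two directions.

*Large short-range potentials.* For $n\ge3$, Erdoğan, Goldberg and Schlag [EGS] treated continuous $A=O(\langle x\rangle^{-1-\epsilon})$ having half a derivative. Goldberg [G] removed the half derivative at the price of roughly $\langle x\rangle^{-3/2}$ decay. Endpoint Schrödinger estimates were obtained in [MMT, DFVV, D]. These require dyadic summability of $r|A|$, together with conditions on derivatives of $A$. See [D] for wave and Klein–Gordon equations, and [EGG] for Dirac equations with large continuous potentials.

*Critical potentials of special form.* Homogeneous potentials $A=\mathbf A(x/r)/r$ were treated in the plane in [FFFP, FZZ, GYZZ]. Jia and Zhang [JZ1, JZ2] treated smooth transversal homogeneous potentials for $n\ge3$. Yang and Zhang [YZ] treated finite sums of Aharonov–Bohm potentials. For $A=0$, the paper [BPST] allows $|V|\lesssim r^{-2}$ under a positivity condition and a repulsivity condition on $\partial_r(rV)$.

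Fanelli and García [FG] gave counterexamples with vector potentials larger than $r^{-1}$ by a power of $r$. To my knowledge, the case of a general field of critical size has remained open.

### 1.2. Results

Let $n\ge2$ and $\mathbb R^n_*=\mathbb R^n\setminus\{0\}$. For $\mathbb C^N$-valued functions consider the form
$$
\mathfrak h(u,v)=\langle D_Au,D_Av\rangle+\langle Wu,D_Av\rangle+\langle D_Au,Wv\rangle+\langle Vu,v\rangle .
$$
Here $A$ is a real one-form, $W=(W_1,\dots,W_n)$ consists of measurable matrices, and $V$ is a measurable Hermitian matrix. The case $N=1$, $W=0$ is the operator $D_A^2+V$. Put
$$
\|u\|_E^2=\|D_Au\|_2^2+\int(|W|^2+|V|)|u|^2 ,
$$
and let $\mathcal Q$ be the closure of $C_c^\infty(\mathbb R^n_*)$ in the norm $\|u\|_E+\|u\|_2$. Fix $M\ge1$ and assume the following.

**(H1)** $A=A_0+A_1$ with real $A_0,A_1\in L^\infty_{\rm loc}(\mathbb R^n_*)$, and on $\mathbb R^n_*$
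$$
|dA_0|\le Mr^{-2},\qquad |V|\le Mr^{-2},\qquad |A_1|+|W|\le m_0(r),
$$
where $m_0$ is nonincreasing and $\int_0^\infty m_0\le M$.

**(H2)** One of the following holds.

* (a) $\mathfrak h(u,u)\ge M^{-1}\|u\|_E^2$ on $\mathcal Q$.
* (b) $n\ge3$, the form $\mathfrak h$ is closed and semibounded on $\mathcal Q$, and for all $u\in\mathcal Q$,
$$\|u\|_E\le M\sup\{|\mathfrak h(u,v)|:v\in\mathcal Q,\ \|v\|_E=1\}.$$

Let $H$ be the self-adjoint operator of $\mathfrak h$. Put $P_+=1_{(0,\infty)}(H)$ and $K=(HP_+)^{1/2}$.

For $2\le p\le\infty$ and $2\le q<\infty$, put
$$\theta=\tfrac12-\tfrac1q,\qquad \gamma=\theta+\tfrac1p .$$
The pair $(p,q)$ is *Schrödinger admissible* if $2/p=n\theta$, and *wave admissible* if $2/p=(n-1)\theta$. The endpoints $p=2$ are included.

**Theorem 1.** *Assume (H1) and (H2), and let $f=P_+f\in L^2$. The following estimates hold with constants depending only on $n,N,M,p,q$.*

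*(i) For every Schrödinger admissible pair,*
$$\|e^{-itH}f\|_{L^p_tL^q_x}\le C\|f\|_2. \tag{1.1}$$

*(ii) If in addition $|A|\le M/r$, then for wave admissible and Schrödinger admissible pairs, respectively,*
$$\||D|^{-\gamma}e^{-itK}f\|_{L^p_tL^q_x}\le C\|f\|_2,\qquad
\|\langle D\rangle^{-\gamma}e^{-it\sqrt{1+K^2}}f\|_{L^p_tL^q_x}\le C\|f\|_2. \tag{1.2}$$

*(iii) For $\Phi(k)=k^2$, $k$ or $\sqrt{1+k^2}$,*
$$\sup_{R>0}R^{-1/2}\|\Phi'(K)^{1/2}e^{-it\Phi(K)}f\|_{L^2(\mathbb R\times B_R)}\le C\|f\|_2 .$$
*If $n\ge3$, then also $\|r^{-1}e^{-itH}f\|_{L^2_{t,x}}\le C\|f\|_2$.*

If $W=0$ and $V\ge0$ is scalar, then (H2a) is automatic and $P_+=1$. Thus **the two bounds $|B|\le Mr^{-2}$ and $0\le V\le Mr^{-2}$ alone imply (1.1)**. In the plane this includes every bounded compactly supported field, with arbitrary flux. The bound on $B$ is optimal:

**Theorem 2.** *Let $\varrho\ge0$ satisfy $\varrho(r)\to\infty$ as $r\to\infty$. There is a smooth real $A$ with $r|A|+r^2|dA|\le\varrho(r)$ such that, for $H=D_A^2$, estimate (1.1) fails for every Schrödinger admissible pair with $q>2$.*

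For the Dirac equation, let $\alpha_1,\dots,\alpha_n,\beta$ be anticommuting Hermitian matrices with square one.

**Corollary 3.** *Let $n\ge3$, $\mathsf m\in\{0,1\}$ and $\mathcal D=\alpha\cdot D_A+\mathsf m\beta+Z$. Suppose that $Z=Z^*$ and, with $m_0$ as in (H1),*
$$r|A|+r^2|dA|\le M,\qquad |Z|\le m_0(r),\qquad \mathsf m|\beta Z+Z\beta|\le Mr^{-2}.$$
*Suppose that $\mathcal D$ is self-adjoint on $H^1$ and that the form of $\mathcal D^2-\mathsf m^2$ satisfies (H2). Then, on the spectral subspace $|\mathcal D|>\mathsf m$, the flow $e^{-it\mathcal D}$ satisfies the first estimate in (1.2) if $\mathsf m=0$, and the second if $\mathsf m=1$.*

*If $A=0$ and $\mathsf m=0$, the two operator assumptions hold, for some $M$, whenever $\mathcal Du=0$ has no nonzero solution in $\dot H^1$.*

**Comparison with earlier work.** Let $n\ge3$. Hardy's inequality gives $\|u\|_E\simeq\|D_Au\|_2$.

* The operators of [DF] satisfy (H1) and (H2a). (For the massive Dirac system we use the bound on the potential under which the proof in [DF] is carried out.) We remove smallness and regularity, reach critical decay, and add the endpoints.
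* Suppose $A_0=0$ and $r^2V\to0$ as $r\to0$ and as $r\to\infty$. Since also $rm_0(r)\to0$ at both ends, $\mathfrak h$ is a compact perturbation of the Dirichlet form on $\dot H^1$. By the Fredholm alternative, (H2b) holds for some $M$ exactly when $Hu=0$ has no nonzero solution in $\dot H^1$. This is the usual assumption that zero is neither an eigenvalue nor a resonance. Negative eigenvalues are allowed. So (1.1) extends [EGS, G] to the endpoint and to measurable $A$.
* The positivity assumptions of [JZ1] and [BPST] imply (H2a). So (1.1) removes homogeneity and smoothness from the former, and repulsivity from the latter.

Inhomogeneous Schrödinger estimates follow from (1.1) by the Christ–Kiselev lemma, except at the double endpoint, which we do not claim. We also do not treat several singular points, as in [YZ].

### 1.3. Method

The hypotheses are scale invariant. Littlewood–Paley theory in time therefore reduces the problem to one interval of energies, provided all constants depend only on $M$. On that interval we prove a Morawetz estimate by a Carleman argument. The radial energy functional we use comes from [CV, Da]; see also [RT], and [LSV] for resolvent bounds with bounded measurable magnetic potentials. Condition (H2b) is modelled on [MST].

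A critical magnetic potential is not an integrable perturbation of $-\Delta$. The main new step, in Section 5, overcomes this. We decompose the solution into pieces of dyadic angular momentum $\ell$, and put each piece in the Coulomb gauge of the sphere of radius $\ell$. The pieces then solve the free equation with integrable errors that are square summable in $\ell$. Frequency-dependent gauges are familiar from wave maps [T]. Finally we transfer the free estimates to each piece, using an idea of Ionescu and Kenig [IK].

## 2. Standard tools

Implicit constants depend only on $n,N,M,p,q$. In sums, $\ell$ and $R$ range over $1,2,4,\dots$. Let $\mathbb S=S^{n-1}$ and $\mathsf D=-i\nabla_{\mathbb S}$.

**(T1) Free estimates.** Estimates (1.1) and (1.2) hold for $H=-\Delta$; see [KT], [MNO] and the appendix of [DF].

**(T2) Diamagnetic inequality.** Let $H^1_A$ be the space of $u\in H^1_{\rm loc}(\mathbb R^n_*)$ with $u,D_Au\in L^2$. For such $u$ we have $|\nabla|u||\le|D_Au|$, and $|u|\in H^1(\mathbb R^n)$ because a point has zero capacity. Hence the Sobolev, Poincaré and (for $n\ge3$) Hardy inequalities apply with $D_A$ in place of $\nabla$.

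**(T3) Littlewood–Paley theory in time.** Let $2\le p,q<\infty$. If $u_j$, $j\in\mathbb Z$, has time frequencies of modulus in $[2^j,2^{j+1}]$, then
$$\Big\|\sum u_j\Big\|_{L^pL^q}^2\lesssim\sum\|u_j\|_{L^pL^q}^2 .$$
This follows from the Littlewood–Paley theorem with values in the UMD space $L^q$ [HNVW] and Minkowski's inequality.

**(T4) Littlewood–Paley theory on the sphere.** Fix a smooth nonincreasing $\phi$ equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Put
$$\Pi_{\le\ell}=\phi(-\ell^{-2}\Delta_{\mathbb S}),\quad \Pi_{>\ell}=1-\Pi_{\le\ell},\quad \Pi_1=\Pi_{\le1},\quad \Pi_\ell=\Pi_{\le\ell}-\Pi_{\le\ell/2}\ \ (\ell\ge2).$$
The first derivatives of the kernel of $\Pi_{\le\ell}$ are $O(\ell^{n}(1+\ell\,{\rm dist})^{-n-1})$. For $2\le q<\infty$,
$$\Big\|\sum F_\ell\Big\|_{L^q(\mathbb S)}^2\lesssim\sum\|F_\ell\|_{L^q(\mathbb S)}^2\qquad\text{if }F_\ell\in\operatorname{Ran}\Pi_\ell. \tag{2.1}$$
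Both facts are standard consequences of the semiclassical functional calculus; see [BGT, §2].

For a one-form $b$ and $\Pi\in\{\Pi_\ell,\Pi_{>\ell}\}$, it follows that
$$\|[b\cdot\mathsf D,\Pi]\|_{L^2\to L^2}\lesssim\|b\|_{C^1}. \tag{2.2}$$
Indeed, $b\cdot\mathsf D$ is a finite sum of terms $c\,\Theta$, where $\Theta$ is a rotation field and $\|c\|_{C^1}\lesssim\|b\|_{C^1}$. Since $\Theta$ commutes with $\Pi_{\le\ell}$,
$$[c\Theta,\Pi_{\le\ell}]=[c,\Theta\Pi_{\le\ell}]+\Pi_{\le\ell}\circ(\Theta c).$$
The second term is bounded, and Schur's test bounds the first.

## 3. Preparations

Sections 3–6 concern frequencies $k\in I=[\kappa,2\kappa]$, where $\kappa\in(0,\frac12]$ is fixed by the next lemma. This lemma is the only place where the inequalities in (H2) are used.

**Lemma 3.1.** *There is $\kappa=\kappa(n,N,M)$ such that, if $k\in I$, $u\in\operatorname{Dom}H$ and $(H-k^2)u=F$, then*
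$$\|u\|_{H^1_A(B_3)}\lesssim\|F\|_2+\|u\|_{H^1_A(B_4\setminus B_3)}.$$

*Proof.* Take a real $\zeta\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. By Poincaré's inequality, $\|\zeta u\|_2\lesssim\|\zeta u\|_E$. We may assume $\zeta u\neq0$. There is $v\in\mathcal Q$ with
$$\|v\|_E=1,\qquad \|v\|_{L^2(B_4)}\lesssim1,\qquad \|\zeta u\|_E\le2M|\mathfrak h(\zeta u,v)|.$$
In case (a), take $v=\zeta u/\|\zeta u\|_E$. In case (b), use the hypothesis and Hardy's inequality. Now
$$\mathfrak h(\zeta u,v)=\langle k^2u+F,\zeta v\rangle+\langle(D\zeta)u,(D_A+W)v\rangle-\langle(D_A+W)u,(D\zeta)v\rangle .$$
Hence
$$\|\zeta u\|_E\le C\big(\kappa^2\|\zeta u\|_E+\|F\|_2+\|u\|_{H^1_A(B_4\setminus B_3)}\big),$$
with $C$ independent of $\kappa$. Choose $\kappa$ with $C\kappa^2\le\frac12$. ∎

### The gauge

Let $\Omega=\{r>1\}$. Hypotheses (H1) and (H2) are invariant under locally Lipschitz gauge transformations $\mathbb R^n_*\to U(1)$.

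**Lemma 3.2.** *After such a transformation, $A=\mathcal A+S$ on $\Omega$, where $|S|\lesssim m_0+r^{-3/2}$ and $\mathcal A$ is smooth on $\overline\Omega$ with no $dr$ component. Viewed in polar coordinates as a family $a(r)$ of real one-forms on $\mathbb S$, it satisfies*
$$\|a'(r)\|_{C^0}\lesssim r^{-1},\qquad\|a(r)\|_{C^0}\lesssim\log 2r,\qquad\|a(r)\|_{C^1}\lesssim r^{1/2}. \tag{3.1}$$
*For each $\ell\ge1$ there is a smooth $g_\ell:\mathbb S\to U(1)$ such that $b_\ell=-ig_\ell^{-1}dg_\ell$ satisfies*
$$\|b_\ell\|_{C^0}\lesssim\log2\ell,\qquad\|b_\ell\|_{C^1}\lesssim\ell^{1/2},\qquad\|a(r)-b_\ell\|_{C^0}\lesssim\log(2r/\ell)\quad(r\ge\ell). \tag{3.2}$$

*Proof.* We use de Rham's regularization at scale $\epsilon(x)=r^{1/2}/4$. For $r>\frac12$ and $|z|\le1$, put $\Psi_z(x)=x+\epsilon(x)z$. Then $|\Psi_z(x)|\simeq r$ and $|\nabla\Psi_z-\mathrm{Id}|\le\frac14$. Take a real $\eta\in C_c^\infty(B_1)$ of integral one, and set
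$$\tilde A=\int\Psi_z^*A_0\,\eta(z)\,dz,\qquad \tilde B=d\tilde A=\int\Psi_z^*(dA_0)\,\eta(z)\,dz .$$
Substituting $y=\Psi_z(x)$ puts all $x$-derivatives on a smooth kernel. So $\tilde A$ is smooth, and
$$|\tilde B|\lesssim r^{-2},\qquad|\nabla\tilde B|\lesssim r^{-5/2}. \tag{3.3}$$

The homotopy formula gives $\tilde A-A_0=d\varphi_0+S_0$, where
$$\varphi_0(x)=\int\!\!\int_0^1A_0(\Psi_{tz}x)[\epsilon z]\,dt\,\eta(z)dz,$$
$$S_0(x)[\xi]=\int\!\!\int_0^1dA_0(\Psi_{tz}x)[\epsilon z,\nabla\Psi_{tz}(x)\xi]\,dt\,\eta(z)dz .$$
For nonsmooth $A_0$ this follows by mollification and dominated convergence. We have $|S_0|\lesssim r^{-3/2}$. Also $\varphi_0$ is locally Lipschitz, since $d\varphi_0\in L^\infty_{\rm loc}$.

Gauge away $d\varphi_0$, and put $S=A_1-S_0$. Then gauge away the radial component of $\tilde A$ by integrating it along rays from $r=1$. The resulting forms $a(r)$ satisfy $a'(r)(\omega)[\xi]=r\tilde B(r\omega)[\omega,\xi]$, and $d_{\mathbb S}a(r)$ is the pullback of $\tilde B$ by $\omega\mapsto r\omega$. By (3.3), for $i=0,1$,
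$$\|a'(r)\|_{C^i}\lesssim r^{-1+i/2},\qquad\|d_{\mathbb S}a(r)\|_{C^i}\lesssim r^{i/2}. \tag{3.4}$$

We claim that there is $g_\ell$ with $\|a(\ell)-b_\ell\|_{C^i}\lesssim\ell^{i/2}$ for $i=0,1$.

If $n\ge3$, use the Hodge decomposition $a(\ell)=d\varphi+c$ with $\operatorname{div}c=0$. There are no nonzero harmonic one-forms on $\mathbb S$. So elliptic estimates in $L^{2n}$ and Sobolev embedding give $\|c\|_{C^i}\lesssim\|dc\|_{C^i}$. Take $g_\ell$ to be the gauge factor with $b_\ell=d\varphi$.

If $n=2$, write $a(\ell)=d\varphi+(j+c)\,d\vartheta$, where $\vartheta$ is the polar angle, $j\in\mathbb Z$ and $c\in[0,1)$. Take the gauge factor with $b_\ell=d\varphi+j\,d\vartheta$. This proves the claim.

Apply the gauge transformation given by the claim for $\ell=1$. It preserves (3.4) and makes $\|a(1)\|_{C^1}\lesssim1$. Integrating (3.4) gives (3.1), and the claim then gives (3.2). Finally, extend the total gauge factor to $0<r<1$ by making it constant along rays. ∎

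We work in this gauge until Proposition 6.2.

### The exterior equation

Call a locally Lipschitz function $m$ on $[1,\infty)$ a *weight* if
$$r^{-3/2}\le m\le r^{-1},\qquad|m'|\le\frac{3m}{2r},\qquad\int_1^\infty m\le10. \tag{3.5}$$
Let $\pi_R(r)=r^{-1}\min(r/R,R/r)^{1/2}$, which has integral $4$ over $(0,\infty)$. Since $\sum_RRm_0(R)\le2M$, the function
$$m=\max\Big(\pi_1,\ \frac1{2M}\sum_RRm_0(R)\pi_R\Big)$$
is a weight. So is $\max(m,\pi_R)$ for every $R\ge1$. Moreover $m_0\lesssim m$ on $[1,\infty)$, and $\sum_RRm(R)\lesssim1$.

Put $c_n=(n-1)(n-3)/4$ and $P=D_{\mathcal A}^2-c_nr^{-2}$, so that
$$r^{\frac{n-1}2}Pr^{-\frac{n-1}2}=-\partial_r^2+r^{-2}(\mathsf D+a)^2 .$$
Fix a smooth nondecreasing $\chi(r)$ with $\chi=0$ for $r\le1$ and $\chi=1$ for $r\ge2$. Suppose that $u\in H^1_{\rm loc}(\mathbb R^n_*)$ solves $(H-k^2)u=F$ weakly. Expanding the form gives, on $\Omega$,
$$
\begin{gathered}
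(P-k^2)(\chi u)=\chi F+G_0+D_{\mathcal A}\cdot G_1,\\
|G_0|\lesssim m(|u|+|D_{\mathcal A}u|),\qquad|G_1|\lesssim m|u|.
\end{gathered} \tag{3.6}
$$
Here $G_1=-\chi(S+W)u$. Both $G_0$ and $G_1$ are linear in $u$, with coefficients independent of $k$.

The next lemma lets us remove the divergence term. Note that $\mathcal A$ is bounded on $\Omega$.

**Lemma 3.3.** *Let $\Lambda\ge1$ be a bounded function on $\Omega$. Let $\sigma>0$ be locally Lipschitz with $|\nabla\sigma|\le\Lambda\sigma/4$. For $G\in L^2(\Omega)$, the solution $y\in H^1_0(\Omega)$ of $(D_{\mathcal A}^2+\Lambda^2)y=D_{\mathcal A}\cdot G$ satisfies*
$$\|\sigma D_{\mathcal A}y\|_2+\|\sigma\Lambda y\|_2\le C\|\sigma G\|_2$$
*with an absolute constant $C$.*

*Proof.* The solution exists by the Lax–Milgram lemma. By truncation and monotone convergence we may assume that $\sigma$ is bounded. Call the two norms on the left $x_1$ and $x_2$. Testing with $\sigma^2y$ gives
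$$x_1^2+x_2^2\le\tfrac12x_1x_2+\|\sigma G\|_2\,(x_1+\tfrac12x_2).\qquad∎$$

## 4. A uniform Morawetz estimate

Let $\tilde m$ be any weight and let $\tau\ge2$. Define
$$\mu=\max\big(\tilde m,\ r^{-1}\min(1,\tau^{3/2}r^{-1/2})\big),\qquad\psi=\tau\mu\min(r,\tau^3)^{1/2},\qquad s=1+\psi,$$
$$\varphi=\int_1^r\psi,\qquad\Gamma=\exp\Big(\frac32\int_1^r\mu\Big),\qquad\rho=\Gamma^{1/2}e^\varphi .$$
The function $\mu$ satisfies the pointwise conditions in (3.5). For $r\le\tau^3$ we have $\mu=1/r$ and $\psi=\tau r^{-1/2}$. For all $r\ge1$,
$$\tau\mu\le\psi\le\tau,\qquad|\psi'|\le\frac{3\psi}{2r},\qquad1\le\rho\le C_\tau .$$
Let $D^\perp_{\mathcal A}$ be the component of $D_{\mathcal A}$ orthogonal to $x$, and put
$$\mathcal N(u)^2=\int_\Omega\rho^2\Big(\mu|D_{\mathcal A}u|^2+\mu s^2|u|^2+r^{-1}|D^\perp_{\mathcal A}u|^2\Big)dx .$$
Until $\tau$ is fixed, only the constants denoted $C_\tau$ depend on it. No constant depends on $\tilde m$.

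**Lemma 4.1.** *Let $\tau$ be sufficiently large, $k\in I$ and $u\in H^1_0(\Omega)$. If $(P-k^2)u=F+G_0+D_{\mathcal A}\cdot G_1$ with $F,G_0,G_1\in L^2$, then*
$$\mathcal N(u)^2\le\frac C\tau\int_\Omega\frac{\rho^2}\mu\big(|G_0|^2+s^2|G_1|^2\big)+C_\tau\|F\|_2\big(\|u\|_{H^1}+\|G_1\|_2\big).$$

*Proof.* **Case $G_1=0$.** By elliptic regularity, $u$ is $H^2$ on bounded subsets of $\Omega$. Put
$$w=e^\varphi r^{\frac{n-1}2}u,\qquad g=e^\varphi r^{\frac{n-1}2}(F+G_0).$$
Then
$$g=-w''+2\psi w'+(\psi'-\psi^2-k^2)w+r^{-2}(\mathsf D+a)^2w .$$
With norms taken in $L^2(\mathbb S)$, define
$$T=r^{-2}\|(\mathsf D+a)w\|^2,\qquad\mathcal E=\|w'\|^2+(k^2+\psi^2)\|w\|^2-T .$$
Differentiating and using the equation, we get
$$
\begin{aligned}
\mathcal E'={}&-2\operatorname{Re}\langle g,w'\rangle+4\psi\|w'\|^2+2\psi'\operatorname{Re}\langle w,w'\rangle+2\psi\psi'\|w\|^2\\
&+\frac2rT-\frac2{r^2}\operatorname{Re}\langle a'w,(\mathsf D+a)w\rangle .
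\end{aligned}
$$
The third term is at least $-\psi\|w'\|^2-\psi^{-1}\psi'^2\|w\|^2$. By (3.1), the last term is at least $-T/(4r)-Cr^{-3}\|w\|^2$. Since $\Gamma'/\Gamma=\frac32\mu\le\frac3{2r}$, we obtain
$$\Gamma^{-1}(\Gamma\mathcal E)'\ge3\psi\|w'\|^2+\frac T{4r}+Q\|w\|^2-2\|g\|\|w'\|,$$
where
$$Q=\tfrac32\mu(k^2+\psi^2)+2\psi\psi'-\psi^{-1}\psi'^2-Cr^{-3}.$$

For $r<\tau^3$ we have
$$2\psi\psi'=-\mu\psi^2,\qquad\psi^{-1}\psi'^2\le\frac{\mu\psi^2}{4\tau},\qquad r^{-3}\le\frac{\mu\psi^2}{\tau^2}.$$
For $r>\tau^3$ we have $\psi=\tau^{5/2}\mu$, and so
$$2|\psi\psi'|\le3\tau^5\mu r^{-2}\le\frac{3\mu}\tau,\qquad\psi^{-1}\psi'^2\le3\mu\tau^{-7/2},\qquad r^{-3}\le\mu\tau^{-9/2}.$$
Hence, for large $\tau$, $Q\ge\frac14\mu(k^2+\psi^2)\gtrsim\mu s^2$ everywhere.

Now $\mathcal E(1)=\|w'(1)\|^2\ge0$. Also $\Gamma\mathcal E\in L^1(1,\infty)$, so it tends to zero along a sequence of radii. Integration gives
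$$\int_1^\infty\Gamma\big(\psi\|w'\|^2+\mu s^2\|w\|^2+T/r\big)dr\lesssim\int_1^\infty\Gamma\|g\|\|w'\|\,dr .$$
The left side controls $\mathcal N(u)^2$, because $\mu\le\psi$ and $e^\varphi r^{(n-1)/2}|\partial_ru|\lesssim|w'|+s|w|$. On the right, $F$ contributes at most $C_\tau\|F\|_2\|u\|_{H^1}$. For $G_0$, use Cauchy–Schwarz, absorb the term $\int\Gamma\psi\|w'\|^2$, and use $\psi\ge\tau\mu$.

**General case.** Put $\sigma=\rho\mu^{-1/2}s$. Then $|\sigma'|/\sigma\le\psi+3\le3s$. Let $y$ be given by Lemma 3.3 with $\Lambda=12s$ and $G=G_1$. That lemma, used with $\sigma$ and with the constant function $1$, gives
$$\|\sigma D_{\mathcal A}y\|_2+\|\sigma sy\|_2\lesssim\|\sigma G_1\|_2,\qquad\|y\|_{H^1}\lesssim\|G_1\|_2 .$$
Since $\rho^2=\mu s^{-2}\sigma^2\le\sigma^2/\tau$, we have $\mathcal N(y)^2\lesssim\tau^{-1}\|\sigma G_1\|_2^2$. Moreover,
$$(P-k^2)(u-y)=F+G_0+(\Lambda^2+k^2+c_nr^{-2})y .$$
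The last term is $O(s^2|y|)$, and $\|\rho\mu^{-1/2}s^2y\|_2=\|\sigma sy\|_2$. Apply the first case to $u-y$. ∎

Define
$$\|u\|_X^2=\sup_{R\ge1}\frac1R\int_{B_R}(|u|^2+|D_Au|^2)+\int_{r>2}r^{-1}|D^\perp_{\mathcal A}u|^2 .$$

**Proposition 4.2.** *If $k\in I$, $u\in\operatorname{Dom}H$ and $F=(H-k^2)u$, then*
$$\|u\|_X^2\lesssim\|F\|_2(\|u\|_2+\|F\|_2).$$

*Proof.* Call the right side $J$. The coefficients are bounded on $\Omega$, so testing the equation with $\chi^2u$ gives $\|\chi u\|_{H^1}\lesssim\|u\|_2+\|F\|_2$.

Apply Lemma 4.1 to (3.6), with $\tilde m=\max(m,\pi_R)$. Split the integral at $r=2$, and use $m\le\mu$ and $s\le2\tau$. This gives
$$\mathcal N(\chi u)^2\le C\tau^{-1}\mathcal N(\chi u)^2+C\tau\rho(2)^2\|u\|^2_{H^1_A(B_2)}+C_\tau J .$$
By Lemma 3.1,
$$\|u\|_{H^1_A(B_3)}^2\lesssim\|F\|_2^2+\rho(3)^{-2}\mathcal N(\chi u)^2 .$$
Since $\rho(3)/\rho(2)\ge e^{\tau/2}$, we may fix $\tau$ so large that both multiples of $\mathcal N(\chi u)^2$ are absorbed. Thus
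$$\mathcal N(\chi u)^2+\|u\|^2_{H^1_A(B_3)}\lesssim J,$$
uniformly in $R$. As $\mu\gtrsim1/R$ on $[R,2R]$, the proposition follows. ∎

**Lemma 4.3.** *Let $f=1_I(K)f$. There is a function $U(k,x)$ such that $(H-k^2)U(k)=0$ weakly on $\mathbb R^n_*$ for almost every $k\in I$, and*
$$\int_I\|U(k)\|_X^2\,dk\lesssim\|f\|_2^2,\qquad b(K)f=\int_Ib(k)U(k)\,dk\quad\text{for all }b\in C(I). \tag{4.1}$$

*Proof.* Let $J\subset I$ be an interval. Proposition 4.2, applied to $1_J(K)f$ with any $k\in J$, gives
$$\|1_J(K)f\|_X^2\lesssim|J|\,\|1_J(K)f\|_2^2. \tag{4.2}$$
Let $\mathcal X$ be the Hilbert space with squared norm $\int\langle x\rangle^{-2}(|u|^2+|D_Au|^2)$. The $X$ norm dominates the $\mathcal X$ norm and is lower semicontinuous on $\mathcal X$.

By (4.2) and Cauchy–Schwarz, the map $k\mapsto1_{[\kappa,k]}(K)f$ is absolutely continuous into $\mathcal X$ and vanishes at $\kappa$. Let $U$ be its derivative. Applying (4.2) to difference quotients gives, for almost every $k$,
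$$\|U(k)\|_X^2\lesssim\frac d{dk}\|1_{[\kappa,k]}(K)f\|_2^2 .$$
This proves the bound in (4.1). The formula for $b(K)f$ holds for step functions, and hence for continuous $b$. Finally,
$$\|(H-k^2)\epsilon^{-1}1_{(k,k+\epsilon]}(K)f\|_2\lesssim\|1_{(k,k+\epsilon]}(K)f\|_2\to0\qquad(\epsilon\to0),$$
which gives the equation. ∎

## 5. Decomposition into almost free waves

In this section $\|\cdot\|$ is the norm of $\mathcal H=L^2(I\times\mathbb S)$, on which $k$ acts by multiplication. Put $\|w\|_{(1)}=\|w\|+\|\mathsf Dw\|$. For $\mathcal H$-valued functions of $r\ge1$, define
$$\|h\|_Y=\sum_RR^{1/2}\|h\|_{L^2([R,2R];\mathcal H)},\qquad\|v\|_{Y^*}=\sup_RR^{-1/2}\|v\|_{L^2([R,2R];\mathcal H)} .$$
Let
$$\mathcal L=-\partial_r^2-k^2-r^{-2}\Delta_{\mathbb S},\qquad\|v\|_{\mathcal Z}=\|v\|_{Y^*}+\|\mathcal Lv\|_Y .$$

**Proposition 5.1.** *Let $U$ be as in Lemma 4.3, with $\|f\|_2=1$. Then there is a locally finite decomposition*
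$$U=U_0+r^{-\frac{n-1}2}\sum_\ell g_\ell^{-1}(v_\ell+z_\ell)$$
*such that*
$$\|U_0\|_{L^2(I;H^1_A)}^2+\sum_\ell\big(\|v_\ell\|_{\mathcal Z}^2+\|z_\ell\|_{\mathcal Z}^2\big)\lesssim1 .$$
*All $v_\ell$ and $z_\ell$ vanish for $r\le2$. The function $g_\ell^{-1}v_\ell$ takes values in $\operatorname{Ran}\Pi_\ell$. The $z_\ell$ are supported in annuli with bounded overlap.*

*Proof.* **Step 1: the radial equation.** Apply (3.6) to $U(k)$, with $F=0$. By (4.1) and $\sum Rm(R)\lesssim1$, the functions $m^{-1/2}G_0$ and $m^{-1/2}G_1$ have norm $O(1)$ in $L^2(I\times\Omega)$.

Let $y(k)$ be given by Lemma 3.3 with $\Lambda=3$, $\sigma=m^{-1/2}$ and $G=G_1(k)$. Then $m^{-1/2}y$ and $m^{-1/2}D_{\mathcal A}y$ also have norm $O(1)$, and
$$(P-k^2)(\chi U-y)=G_0+(9+k^2+c_nr^{-2})y .$$
Put $w=r^{(n-1)/2}(\chi U-y)$. By elliptic regularity it is locally $H^2$ in $r>1$, with values in $L^2(I)$.

By (3.1), $(\mathsf D+a)^2=-\Delta_{\mathbb S}+2a\cdot\mathsf D+O(r^{1/2})$, where the last term is a multiplication operator. We also have $\|h\|_Y\lesssim\|m^{-1/2}h\|_{L^2}$ and $\|r^{-3/2}w\|_Y\lesssim\|w\|_{Y^*}$. Therefore
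$$\mathcal Lw+2r^{-2}a\cdot\mathsf Dw=h,\qquad\|h\|_Y+\|w\|_{Y^*}\lesssim1. \tag{5.1}$$
The tangential term in the $X$ norm, together with the bound on $y$, gives $\int r^{-3}\|(\mathsf D+a)w\|^2dr\lesssim1$. Since $|a|\lesssim\log2r$, it follows that
$$\sum_R\nu_R^2\lesssim1,\qquad\text{where }\nu_R^2=R^{-3}\int_R^{2R}\|w\|_{(1)}^2\,dr. \tag{5.2}$$

**Step 2: the pieces.** Let $L\ge4$ be a large power of two, to be fixed in Step 5. Until then, dependence on $L$ is shown explicitly. Put
$$\chi_\ell(r)=\chi\big(r/(L\ell)\big),\qquad\zeta_\ell=\chi_\ell-\chi_{2\ell},$$
$$v_\ell=g_\ell\chi_\ell\Pi_\ell w,\qquad z_\ell=g_\ell\zeta_\ell\Pi_{>\ell}w,\qquad U_0=(1-\chi_1)U+\chi_1y .$$
The cutoff $\zeta_\ell$ is supported in $[L\ell,4L\ell]$. We have $\sum\zeta_\ell=\chi_1$ and $\sum\zeta_\ell\Pi_{\le\ell}=\sum\chi_\ell\Pi_\ell$. These identities give the stated decomposition. Also $\|U_0\|_{L^2H^1_A}\le C_L$.

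Let $(\eta,\Pi)$ stand for either $(\chi_\ell,\Pi_\ell)$ or $(\zeta_\ell,\Pi_{>\ell})$. We have
$$g_\ell^{-1}\mathcal Lg_\ell=\mathcal L+r^{-2}\big(2b_\ell\cdot\mathsf D+|b_\ell|^2-i\operatorname{div}b_\ell\big).$$
Using (5.1), (2.2) and (3.2), we get
$$
\begin{aligned}
g_\ell^{-1}\mathcal L(g_\ell\eta\Pi w)={}&-2\eta r^{-2}\Pi\big((a-b_\ell)\cdot\mathsf Dw\big)\\
&+\big[\eta\Pi h+\eta\mathcal R_\ell-2\eta'\Pi w'-\eta''\Pi w\big],
\end{aligned} \tag{5.3}
$$
where $\|\mathcal R_\ell(r)\|\lesssim\ell^{1/2}r^{-2}\|w(r)\|$.

**Step 3: the bracket in (5.3), and the pieces $z_\ell$.** We show that the $Y$ norms of the bracket are square summable in $\ell$, with sum at most $C_L$.

First, $\sum_\ell\|\eta\Pi h\|_Y^2\lesssim\|h\|_Y^2$. For $(\chi_\ell,\Pi_\ell)$ this follows from almost orthogonality and Minkowski's inequality. For $(\zeta_\ell,\Pi_{>\ell})$ it follows from bounded overlap.

Second, $\|\eta\mathcal R_\ell\|_Y\lesssim\sum_{R\ge\ell}\ell^{1/2}R^{-1}\lesssim\ell^{-1/2}$.

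Third, $\|\Pi w\|\lesssim\ell^{-1}\|w\|_{(1)}$. Take a cutoff $\tilde\eta(r)$ equal to $1$ on $[L\ell,4L\ell]$ and supported in $[L\ell/2,8L\ell]$. Pair the equation
$$\mathcal L\Pi w=\Pi(h-2r^{-2}a\cdot\mathsf Dw)$$
with $\tilde\eta^2\Pi w$ and integrate by parts. The angular term is nonnegative and can be dropped. This gives
$$\frac1\ell\int_{L\ell}^{4L\ell}\big(\|\Pi w\|^2+\|\Pi w'\|^2\big)dr\le C_L\int_{L\ell/2}^{8L\ell}\big(r^{-3}\|w\|_{(1)}^2+\|h\|^2\big)dr. \tag{5.4}$$
The right side is summable in $\ell$, by (5.1) and (5.2). The left side controls $\|2\eta'\Pi w'+\eta''\Pi w\|_Y^2$. This proves the assertion about the bracket.

Estimate (5.4) also controls $\|z_\ell\|_{Y^*}^2$. On the support of $\zeta_\ell$ we have $|a-b_\ell|\le C_L$. So for $z_\ell$, the first term on the right of (5.3) has $Y$ norm at most $C_L(\nu_{L\ell}+\nu_{2L\ell})$. Hence $\sum\|z_\ell\|_{\mathcal Z}^2\le C_L$.

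**Step 4: an energy estimate for $v_\ell$.** Fix a dyadic $R_*$, and put
$$e_\ell=\sup_{r\le R_*}\|v_\ell(r)\|,\qquad d_\ell=\|1_{r\le R_*}\mathcal Lv_\ell\|_Y .$$
These numbers are finite, and only finitely many are nonzero.

By (3.2), $\|\mathsf Dv_\ell\|\lesssim\ell\|v_\ell\|$. Also $v_\ell=0$ for $r\le L\ell$. So for large $L$,
$$\mathcal E_\ell:=\|v_\ell'\|^2+\|kv_\ell\|^2-r^{-2}\|\mathsf Dv_\ell\|^2\simeq\|v_\ell'\|^2+\|v_\ell\|^2 .$$
Moreover,
$$\mathcal E_\ell'=2r^{-3}\|\mathsf Dv_\ell\|^2-2\operatorname{Re}\langle\mathcal Lv_\ell,v_\ell'\rangle\lesssim\ell^2r^{-3}\mathcal E_\ell+\|\mathcal Lv_\ell\|\,\mathcal E_\ell^{1/2}.$$
Gronwall's inequality, started at $r=L\ell$, gives
$$e_\ell\lesssim\int_1^{R_*}\|\mathcal Lv_\ell\|\,dr\lesssim d_\ell, \tag{5.5}$$
uniformly in $L$ and $R_*$.

**Step 5: coupling between angular frequencies.** Let $R$ be dyadic with $L\ell\le R<R_*$, and let $r\in[R,2R]$. Put $c=a(r)-b_\ell$. Then $|c|\lesssim\log(2R/\ell)$ and $|\operatorname{div}c|\lesssim R^{1/2}$. With $j$ dyadic, write
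$$w=\sum_{j\le R/(2L)}\Pi_jw+w^\sharp .$$
For these $j$ we have $\chi_j(r)=1$, so $\|\Pi_jw\|\le e_j$. Also $\|w^\sharp\|\lesssim(L/R)\|w\|_{(1)}$.

For the terms with $j\le\ell$, use $\|\mathsf D\Pi_jw\|\le2je_j$. Let $\tilde w$ be the sum of the remaining terms, including $w^\sharp$, so that $\|\tilde w\|\le\|w\|$. For this part use
$$c\cdot\nabla_{\mathbb S}\tilde w=\operatorname{div}(c\tilde w)-(\operatorname{div}c)\tilde w,\qquad\|\Pi_\ell\operatorname{div}\|_{L^2\to L^2}\le2\ell .$$
We obtain
$$\|\Pi_\ell(c\cdot\mathsf Dw)\|\lesssim\log\frac{2R}\ell\,\Big(\sum_{j\le R/(2L)}\min(j,\ell)\,e_j+\frac{L\ell}R\|w\|_{(1)}\Big)+R^{1/2}\|w\| .$$
Thus the interval $[R,2R]$ contributes to the $Y$ norm of the first term in (5.3) at most a constant times
$$\frac1R\log\frac{2R}\ell\sum_{j\le R/(2L)}\min(j,\ell)\,e_j\;+\;\frac{L\ell}R\log\frac{2R}\ell\;\nu_R\;+\;R^{-1/2}.$$

Sum over $R\ge L\ell$. The last two terms give a square summable sequence in $\ell$, by (5.2) and Young's inequality. In the first term only $R\ge L\max(j,\ell)$ occurs. Together with Step 3, this yields
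$$d_\ell\le C\sum_j\frac{\min(j,\ell)}{L\max(j,\ell)}\log\Big(\frac{2L\max(j,\ell)}\ell\Big)e_j+\delta_\ell,\qquad\sum\delta_\ell^2\le C_L .$$
The row and column sums of this matrix are $O(L^{-1}\log L)$. By Schur's test and (5.5),
$$\Big(\sum d_\ell^2\Big)^{1/2}\le C\,\frac{\log L}L\Big(\sum d_\ell^2\Big)^{1/2}+C_L .$$
Fix $L$ so large that the first term is absorbed. Then $\sum(d_\ell^2+e_\ell^2)\lesssim1$, uniformly in $R_*$. Letting $R_*\to\infty$ gives $\sum\|v_\ell\|_{\mathcal Z}^2\lesssim1$. ∎

## 6. Transference of the free estimates

Let $\Phi\in C^1(I)$ be real with $\Phi'\ge\kappa$. Let $2\le p\le\infty$ and $2\le q<\infty$, with $n\theta<2$. Suppose that
$$\|e^{-it\Phi(|D|)}f\|_{L^pL^q}\le C_0\|f\|_2\qquad\text{whenever }\operatorname{supp}\hat f\subset\{|\xi|\in I\}, \tag{6.1}$$
where $C_0\ge1$. Implicit constants in this section do not depend on $\Phi$ or $C_0$. Put
$$\mathcal Tv(t,x)=\int_Ie^{-it\Phi(k)}v(k,x)\,dk .$$
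For any Hilbert space $\mathcal G$, Plancherel's theorem ($p=2$), Cauchy–Schwarz ($p=\infty$) and interpolation give
$$\|\mathcal Tv\|_{L^p(\mathbb R;\mathcal G)}\lesssim\|v\|_{L^2(I;\mathcal G)}. \tag{6.2}$$
For functions on $I\times\mathbb R^n$, define $Y$ and $Y^*$ as before, using the norms of $L^2(I\times\{R\le|x|<2R\})$, with the first annulus replaced by $B_2$.

**Lemma 6.1.** $\ \|\mathcal Tv\|_{L^pL^q}\lesssim C_0\big(\|v\|_{Y^*}+\|(\Delta+k^2)v\|_Y\big)$.

*Proof.* **Homogeneous case.** Suppose $(\Delta+k^2)v=0$. Expand in an orthonormal basis $\mathsf Y_j$ of spherical harmonics:
$$v(k,r\omega)=\sum_jc_j(k)\,r^{1-n/2}J_{\nu_j}(kr)\,\mathsf Y_j(\omega),\qquad\nu_j=\deg\mathsf Y_j+\tfrac n2-1 .$$
Since $R^{-1}\int_0^RrJ_\nu(kr)^2dr\to(\pi k)^{-1}$, Fatou's lemma gives $\sum_j\int_I|c_j|^2dk\lesssim\|v\|_{Y^*}^2$. By the formula for the Fourier transform of a spherical harmonic,
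$$v(k,x)=\int_{\mathbb S}e^{ikx\cdot\omega}g(k,\omega)\,d\omega,\qquad\|g\|_{L^2(I\times\mathbb S)}\lesssim\|v\|_{Y^*}.$$
So $\mathcal Tv$ is a free solution with data of norm $O(\|v\|_{Y^*})$, and (6.1) applies.

**General case.** Put $G=(-\Delta-k^2)v$. It suffices to construct one solution $\tilde v$ of $(-\Delta-k^2)\tilde v=G$ with
$$\|\tilde v\|_{Y^*}+C_0^{-1}\|\mathcal T\tilde v\|_{L^pL^q}\lesssim\|G\|_Y ,$$
because the homogeneous case then applies to $v-\tilde v$.

Choose $\phi_1,\dots,\phi_n\in C_c^\infty(\mathbb R^n)$ with sum $1$ near the unit sphere, such that $|\xi|^2-\xi_j^2\le1-\frac1{2n}$ on $\operatorname{supp}\phi_j$. Put $\phi_0=1-\sum_{j\ge1}\phi_j$ and $G^j=\phi_j(D/k)G$. We solve for each $G^j$ separately.

For $j=0$, the solution $(|D|^2-k^2)^{-1}G^0$ has norm $O(\|G\|_Y)$ in $L^2(I;H^2)$. Use (6.2) and $H^2\subset L^q$.

The remaining cases are alike, so take $j=1$ and write $x=(x_1,x')$. The kernels of $\phi_1(D/k)$, $k\in I$, have a common integrable majorant. Together with Cauchy–Schwarz on each annulus, this gives
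$$\|G^1\|_{L^1_{x_1}L^2_{k,x'}}\lesssim\|G\|_{L^1_{x_1}L^2_{k,x'}}\lesssim\|G\|_Y .$$
The symbol of $\Xi=(k^2-|D'|^2)^{1/2}$ is real and bounded below on the Fourier support of $G^1$. For $y\in\mathbb R$ set
$$v_{y,\pm}=\frac i{2\Xi}\,e^{\pm i(x_1-y)\Xi}\,G^1|_{x_1=y}.$$
These functions solve the homogeneous equation on $\mathbb R^n$, and
$$\|v_{y,\pm}\|_{Y^*}\lesssim\|v_{y,\pm}\|_{L^\infty_{x_1}L^2_{k,x'}}\lesssim\big\|G^1|_{x_1=y}\big\|_{L^2_{k,x'}} .$$
The one-dimensional Green function shows that
$$\int_{\mathbb R}\big(1_{x_1>y}\,v_{y,+}+1_{x_1<y}\,v_{y,-}\big)\,dy$$
solves the equation with source $G^1$. The indicator functions commute with $\mathcal T$ and increase neither norm. The homogeneous case and Minkowski's inequality give the required bounds. ∎

**Proposition 6.2.** *Assume (H1), (H2) and (6.1). Let $f=1_I(K)f$ and $u=e^{-it\Phi(K)}f$.*

*(a) If $n\theta\le1$, then $\|u\|_{L^pL^q}\lesssim C_0\|f\|_2$.*

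*(b) Suppose that $|A|\le M/r$ in the original gauge, $\gamma>0$ and $0\le n\theta-\gamma\le\frac12$. Then, in that gauge, $\||D|^{-\gamma}u\|_{L^pL^q}\lesssim C_0\|f\|_2$.*

*Proof.* Normalize $\|f\|_2=1$. By (4.1), $u=\mathcal TU$. Let $v$ be one of the functions $v_\ell,z_\ell$ of Proposition 5.1. Then
$$(-\Delta-k^2)(r^{-\frac{n-1}2}v)=r^{-\frac{n-1}2}(\mathcal L+c_nr^{-2})v,\qquad\|r^{-2}v\|_Y\lesssim\|v\|_{Y^*}.$$
The factor $g_\ell$ is unimodular and independent of $k$. So Lemma 6.1 gives
$$\|\mathcal T(r^{-\frac{n-1}2}g_\ell^{-1}v)\|_{L^pL^q}\lesssim C_0\|v\|_{\mathcal Z}.$$
Sum the terms $v_\ell$ using (2.1) for each fixed $(t,r)$, and the terms $z_\ell$ using bounded overlap. Since $p,q\ge2$, Minkowski's inequality reduces both sums to the square sums bounded in Proposition 5.1. Apply (6.2) to $U_0$. The result is
$$u=u_0+u_1,\qquad\|u_0\|_{L^pH^1_A}\lesssim1,\qquad\|u_1\|_{L^pL^q}\lesssim C_0. \tag{6.3}$$
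Part (a) follows from $H^1_A\subset L^q$.

For (b), return to the original gauge. This does not affect (6.3) or the bounds on $|U|$ and $|D_AU|$. Define $q_1$ by $1/q_1=1/q+\gamma/n$. Then $2\le q_1\le2n/(n-1)$. So $H^1$ and $H^1_A$ embed in $L^{q_1}$, and $|D|^{-\gamma}$ maps $L^{q_1}$ to $L^q$.

Take $\tilde\phi\in C_c^\infty(\mathbb R^n_*)$ equal to $1$ near $\{|\xi|\in I\}$, and write
$$u=(1-\chi)u+(1-\tilde\phi(D))\chi u+\tilde\phi(D)\chi u .$$

The first term is bounded in $L^pH^1_A$, by (4.1) and (6.2).

For the second term, the bound $|A|\le M/r$ gives
$$(-\Delta-k^2)(\chi U)=F_0+\operatorname{div}F_1,\qquad|F_0|+|F_1|\lesssim1_{r>1}\,r^{-1}(|U|+|D_AU|).$$
By (4.1), $F_0$ and $F_1$ are bounded in $L^2(I\times\mathbb R^n)$. Hence $(1-\tilde\phi(D))\chi U$ is bounded in $L^2(I;H^1)$, and the second term is bounded in $L^pH^1$.

For the third term, $|D|^{-\gamma}\tilde\phi(D)$ is convolution with a Schwartz function. It maps both $L^2$ and $L^q$ to $L^q$, so (6.3) applies. ∎

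## 7. Proofs of the main results

### Proof of Theorem 1

The pair $(\infty,2)$ is trivial, so let $p<\infty$. Every admissible pair has $n\theta<2$.

Removing a factor $e^{-it}$ in the Klein–Gordon case, we may take $\Phi(k)=k^2$, $k$ or $\sqrt{1+k^2}-1$. Each of these satisfies $\Phi(2k)\ge2\Phi(k)$. So each set $\{k:2^j\le\Phi(k)<2^{j+1}\}$ lies in an interval $\lambda I$. By (T3), orthogonality and density, it suffices to prove the estimates for $f=1_{\lambda I}(K)f$, uniformly in $\lambda>0$. For (iii), use Plancherel's theorem in $t$ in place of (T3).

The unitary dilation $f\mapsto\lambda^{-n/2}f(\cdot/\lambda)$ transforms $\lambda^{-2}H$ into the operator with coefficients
$$\lambda^{-1}A(\cdot/\lambda),\qquad\lambda^{-1}W(\cdot/\lambda),\qquad\lambda^{-2}V(\cdot/\lambda).$$
This operator satisfies (H1) and (H2) with the same $M$. The condition $|A|\le M/r$ is also preserved.

*Schrödinger and wave equations.* These estimates are scale invariant, so we may take $\lambda=1$. Estimate (1.1) follows from (T1) and Proposition 6.2(a). The wave estimate follows from (T1) and Proposition 6.2(b), because $n\theta-\gamma=1/p$ for wave admissible pairs.

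*Klein–Gordon equation.* Rescale time as well, writing
$$u(t,x)=\lambda^{n/2}\tilde u\big(\lambda^2\langle\lambda\rangle^{-1}t,\lambda x\big).$$
The new phase is $\Phi_\lambda(k)=\langle\lambda\rangle\lambda^{-2}\Phi(\lambda k)$. It satisfies $\Phi_\lambda'=k\langle\lambda\rangle/\langle\lambda k\rangle\ge\kappa$ on $I$. Since $2/p=n\theta$,
$$\|u\|_{L^pL^q}=\langle\lambda\rangle^{1/p}\|\tilde u\|_{L^pL^q}.$$
Thus (T1) gives (6.1) for $\Phi_\lambda$ with $C_0\simeq\langle\lambda\rangle^{\gamma-1/p}=\langle\lambda\rangle^\theta$.

If $\lambda\le1$, use Proposition 6.2(a) and the boundedness of $\langle D\rangle^{-\gamma}$ on $L^q$. If $\lambda\ge1$, note that $n\theta-\gamma=(n-2)\theta/2\in[0,\frac12)$. Proposition 6.2(b) then gives
$$\|\langle D\rangle^{-\gamma}u\|_{L^pL^q}\lesssim\||D|^{-\gamma}u\|_{L^pL^q}\lesssim\lambda^{-\gamma+1/p+\theta}\|f\|_2=\|f\|_2 .$$

*Smoothing.* Rescale to $\lambda=1$. For any phase with positive derivative, Plancherel's theorem gives
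$$\|\Phi'(K)^{1/2}e^{-it\Phi(K)}f\|^2_{L^2(\mathbb R\times B_R)}=2\pi\int_I\|U(k)\|_{L^2(B_R)}^2\,dk .$$
We have $\|U(k)\|^2_{L^2(B_R)}\lesssim R\|U(k)\|_X^2$. For $R\ge1$ this is the definition of $X$. For $R<1$ it follows from Hölder's inequality and $H^1(B_1)\subset L^{2n/(n-1)}(B_1)$. So (4.1) gives the first estimate in (iii), whose form is unchanged by the rescaling. For $n\ge3$, Hardy's inequality near the origin and dyadic summation give $\|r^{-1}U(k)\|_2\lesssim\|U(k)\|_X$. This proves the second estimate, which is also scale invariant. ∎

### Proof of Corollary 3

The anticommutation relations show that $\|\mathcal Du\|_2^2-\mathsf m^2\|u\|_2^2=\mathfrak h(u,u)$, with
$$W_j=\alpha_jZ,\qquad V=Z^2+\mathsf m(\beta Z+Z\beta)-i\sum_{j<l}\alpha_j\alpha_l(\partial_jA_l-\partial_lA_j).$$
These coefficients satisfy (H1) after enlarging $M$, and $\mathcal Q=H^1$ by Hardy's inequality. Hence $H=\mathcal D^2-\mathsf m^2$. On the spectral subspaces $\pm\mathcal D>\mathsf m$ we have $\mathcal D=\pm\sqrt{\mathsf m^2+K^2}$, so Theorem 1(ii) applies.

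Now let $A=0$ and $\mathsf m=0$. Since $rm_0(r)\to0$ at $0$ and at $\infty$, Hardy's inequality and Rellich's theorem show that $Z:\dot H^1\to L^2$ is compact. So $\mathcal D$ is self-adjoint on $H^1$, and $\mathcal D:\dot H^1\to L^2$ is Fredholm. If this map is injective, then $\|\mathcal Du\|_2\ge c\|\nabla u\|_2$ for some $c>0$, which is (H2a). ∎

### Proof of Theorem 2

Write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{n-2}$. Fix a real $A_*\in C_c^\infty(B_2)$ equal to $\frac12(-x_2,x_1,0,\dots,0)$ on $B_1$. Fix a nonzero cutoff $\eta_1(|x'|)\eta_2(x'')\in C_c^\infty(B_1)$ with $\eta_1=1$ near $0$. For $b\ge1$ put
$$f_b=e^{-b|x'|^2/4}\eta_1\eta_2 .$$
The Gaussian is an eigenfunction of the planar Landau Hamiltonian with eigenvalue $b$. Derivatives of $\eta_1$ produce exponentially small errors. Therefore
$$\|(D_{bA_*}^2-b)f_b\|_2\le C_1\|f_b\|_2,\qquad\|f_b\|_2\simeq b^{-1/2},\qquad\|f_b\|_{q'}\simeq b^{-1/q'},$$
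with $C_1$ independent of $b$.

Let $\tilde H$ be any magnetic Laplacian whose smooth potential equals $bA_*$ on $B_1$. By Duhamel's formula,
$$|\langle e^{-it\tilde H}f_b,f_b\rangle|\ge\tfrac12\|f_b\|_2^2\qquad\text{for }|t|\le(2C_1)^{-1}.$$
Hölder's inequality then gives
$$\|e^{-it\tilde H}f_b\|_{L^pL^q}\gtrsim b^{\frac12-\frac1q}\|f_b\|_2. \tag{7.1}$$

Now set
$$A(x)=\sum_{j\ge1}jR_j^{-1}A_*(x/R_j-4e_1),\qquad R_{j+1}\ge4R_j .$$
The $j$-th term is supported in $2R_j\le r\le6R_j$, and these annuli are disjoint. On the $j$-th annulus $r|A|+r^2|dA|\le Cj$. This is at most $\varrho(r)$ if the $R_j$ grow fast enough.

The best constant in (1.1) is invariant under translations and dilations. By (7.1), it is at least $c\,j^{1/2-1/q}$ for every $j$. It is therefore infinite when $q>2$. ∎
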